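\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\lr}[1]{\langle #1\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\Dc}{\mathcal{D}}
\newcommand{\Nc}{\mathcal{N}}
\newcommand{\lac}{\ell^2_{\mathrm{ac}}}
\newcommand{\err}{\mathrm{err}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\sgn}{sgn}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\title[Modified scattering for the Calogero--Moser lattice]{Modified scattering for the infinite Calogero--Moser lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the radiation of every finite-energy solution to the infinite Calogero--Moser lattice, up to an error that vanishes in the energy norm. No smallness or weighted decay is assumed. The radiation is a linear wave with an explicit phase correction, and it scatters when the data are summable. We also find the asymptotic displacement of the particles inside the sound cone.
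\end{abstract}

\maketitle

\section{Introduction}

We study the long-time behavior of the infinite Calogero--Moser lattice
\begin{equation}\label{CM}
\ddot x_n=\sum_{l\neq n}\frac{2}{(x_n-x_l)^3},\qquad n\in\Z ,
\end{equation}
where the positions $x_n=x_n(t)\in\R$ increase strictly with $n$. We write
\[
p_n=\dot x_n,\qquad q_n=x_n-n,\qquad r_n=q_{n+1}-q_n ,
\]
and call $(x,p)$ a \emph{state} if $r,p\in\ell^2(\Z)$. The states are the finite-energy perturbations of the equilibrium $x_n=n$. Each of them generates a global solution.

For finitely many particles, \eqref{CM} was integrated by Moser \cite{Mos}, and the positions are the eigenvalues of a matrix that depends linearly on time (see Olshanetsky and Perelomov \cite{OP}). In that case the particles fly apart. At positive density they interact forever, and \eqref{CM} is a Fermi--Pasta--Ulam--Tsingou chain with forces of infinite range. Polychronakos \cite{Pol} found its solitons and phonons in a continuum approximation. Ingimarson and Pego \cite{IP} obtained exact solitary waves of \eqref{CM} and left the behavior of their perturbations open. Wright \cite{Wri} justified the Benjamin--Ono approximation for long waves.

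For the Toda lattice, long-time asymptotics are known for decaying data (see Kr\"uger and Teschl \cite{KT}), and Mizumachi \cite{Miz} proved asymptotic stability of solitons in the energy space. The results closest to ours concern the Benjamin--Ono equation. Gassot, G\'erard and Miller \cite{GGM} proved soliton resolution with free radiation for regular decaying data. Badreddine, Killip and Vi\c{s}an \cite{BKV} described $L^2$ solutions in moving windows. Pan and Tian \cite{PT} showed that the radiation need not be free without decay. Frank and Read \cite{FR} found its phase correction for all $L^2$ data and constructed an inverse scattering transform. To our knowledge, the radiation of \eqref{CM} has not been determined, even for small finitely supported data. Here waves travel in both directions, and the displacement of the particles enters the phase.

We first describe the linear waves. Let $\omega$ be $2\pi$-periodic with $\omega(k)=\pi k-\frac12k^2$ on $[0,2\pi]$. The linearization of \eqref{CM} is $\ddot q=-\omega(D)^2q$, and the speed of sound is $\pi$. We use the variable
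\[
u:=p+i\Gamma r,\qquad \Gamma:=-\frac{\omega(D)}{e^{iD}-1}.
\]
The operator $\Gamma$ is an isomorphism of real $\ell^2$, so $\|u\|_{\ell^2}$ is equivalent to the energy norm $\|r\|_{\ell^2}+\|p\|_{\ell^2}$. The linearized equation is $\dot u=-i\omega(D)u$. If $\widehat f\in C_0^\infty(0,2\pi)$ is extended by zero, stationary phase gives
\begin{equation}\label{lin}
(e^{-it\omega(D)}f)_n=\frac{e^{i\pi/4}}{\sqrt{2\pi t}}\,\widehat f\Big(\pi-\frac nt\Big)e^{i\phi(t,n)}+o_{\ell^2}(1),
\qquad \phi(t,x):=-\frac{(x-\pi t)^2}{2t}.
\end{equation}

The tails of the data send long sound waves through this wave. Let $\alpha_\pm$ be the continuous functions with
\[
\alpha_\pm(0)=\mp\pi q_0(0),\qquad \alpha_\pm'=p_n(0)\mp\pi r_n(0)\quad\text{on }(n,n+1).
\]
The displacement predicted by d'Alembert's formula is
\[
d(t,n):=\frac{\alpha_-(n+\pi t)-\alpha_+(n-\pi t)}{2\pi}.
\]
A strain $r$ changes the frequency $\omega$ into $(1+r)^{-2}\omega$. Integrating the linear part of this change along a ray leads, up to a function of $n/t$, to the phase
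\[
\Phi(t,n):=\frac{\pi+n/t}{2\pi}\,\alpha_+(n-\pi t)+\frac{\pi-n/t}{2\pi}\,\alpha_-(n+\pi t).
\]

The solitary waves of \cite{IP} are $x_n=\lambda t+Z_\lambda(n-\lambda t)$, where $|\lambda|>\pi$ and $Z_\lambda$ is the inverse function of
\[
y\mapsto y+\frac1\pi\arctan\frac{(\lambda^2-\pi^2)y}{\pi}.
\]
We denote by $r^{\lambda,\sigma}$ and $u^{\lambda,\sigma}$ the sequences $r$ and $u$ of the state $x_n=Z_\lambda(n-\sigma)$, $p_n=\lambda-\lambda Z_\lambda'(n-\sigma)$. For $W\in L^2(-\pi,\pi)$, extended by zero, $W_t(n)$ is the mean of $W$ over $[\frac nt,\frac{n+1}t]$.

\begin{thm}\label{thm}
Let $x(t)$ be the solution to \eqref{CM} generated by an arbitrary state. Then there exist a function $W\in L^2(-\pi,\pi)$, at most countably many distinct speeds $\lambda_j$ with $|\lambda_j|>\pi$ and $\sum_j(\lambda_j^2-\pi^2)<\infty$, and centers $\sigma_j(t)=\lambda_jt+O(t^{1/2})$ such that
\begin{equation}\label{main}
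u_n(t)=t^{-\frac12}W_t(n)\,e^{i\phi(t,n)+i\Phi(t,n)}+\sum_{j\le J}u_n^{\lambda_j,\sigma_j(t)}+\err^J_n(t),
\end{equation}
where
\[
\lim_{J\to\infty}\limsup_{t\to+\infty}\|\err^J(t)\|_{\ell^2}=0 .
\]
Moreover, there exists a function $Q$ such that, as $t\to+\infty$,
\begin{equation}\label{disp}
q_{\lfloor vt\rfloor}(t)-d(t,\lfloor vt\rfloor)\to Q(v)\quad\text{in }L^1_{\mathrm{loc}}(-\pi,\pi).
\end{equation}
\end{thm}

Time reversal gives the corresponding result for $t\to-\infty$. The $\lambda_j$ are the eigenvalues outside $[-\pi,\pi]$ of the Lax matrix $L$, and $|W|^2$ is the spectral density of the vector $g$ defined in \S\ref{S:lax}. If there are finitely many $\lambda_j$, we take $J$ to be their number. The theorem gives no rate of convergence.

\begin{cor}\label{cor}
Assume that $\alpha_+$ has a finite limit at $-\infty$ and $\alpha_-$ has a finite limit at $+\infty$, as is the case if $r(0),p(0)\in\ell^1$. Then the first term on the right of \eqref{main} can be replaced by $e^{-it\omega(D)}u_+$ for some $u_+\in\ell^2$, and $q_{\lfloor vt\rfloor}(t)$ converges in $L^1_{\mathrm{loc}}(-\pi,\pi)$. For every $a\in(1,2]$, there are arbitrarily small data in $\ell^a$ for which no such $u_+$ exists.
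\end{cor}

The proof is organized as follows. In \S\ref{S:lax}, we replace $u$ by a vector $g$ that evolves under a unitary propagator $U(t)$. This propagator conjugates the initial position operator to the vector field $X(t)-tL(t)$. Killip et al.\ \cite{KLMV} used a conserved vector field of this type for the continuum Calogero--Moser models. In \S\ref{S:spec}, we analyze the spectrum of $L$.

The main step is in \S\ref{S:packet}, where we test $U(t)$ by wave packets, in the spirit of Ifrim and Tataru \cite{IT}. An exact flux identity shows that two states which agree on a half-line have the same phase correction. We apply this twice, through an auxiliary state that equals the given one on the far left and is at rest elsewhere. The phase correction then turns out to be $-2\pi$ times the displacement of the auxiliary solution. That solution has small energy, so d'Alembert's formula describes it. No Jost solutions or inverse scattering are needed.

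In \S\ref{S:proof}, we prove \eqref{disp} by deforming the data, and use it to pass from positions to particle labels. We then extract the solitary waves by adapting the argument of \cite{GGM}.

We close this section with our notation. The norm of $\ell^2$ is $\|\cdot\|$, and the inner product is linear in its first argument. We write $\one$ for the constant sequence, $\delta_n$ for the standard basis, and $\lr s=(1+s^2)^{1/2}$. We set $\widehat f(k)=\sum_nf_ne^{-ikn}$ for sequences and $\widehat F(k)=\int Fe^{-ikx}dx$ for functions, and $a(D)$ is the multiplier with symbol $a$. Conditionally convergent sums over $\Z$ are taken symmetrically. Implicit constants may depend on the states and cutoffs involved, but never on $t$.

\section{The Lax pair and the vector field}\label{S:lax}

Set $(S_mr)_n:=(r_n+\dots+r_{n+m-1})/m$. Then $x_{n+m}-x_n=m(1+(S_mr)_n)$ and
\begin{equation}\label{avg}
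\|S_mr\|\le\|r\|,\qquad \|S_mr\|_{\ell^\infty}\le\min\big(\|r\|_{\ell^\infty},m^{-\frac12}\|r\|\big).
\end{equation}
In the next two lemmas, $\eps:=\|r(0)\|+\|p(0)\|$, and the constants depend only on an upper bound for $\eps$ and a lower bound for the initial gaps $1+r_n(0)$.

\begin{lem}\label{lem:GWP}
Every state generates a unique global solution with $r,p\in C^1(\R;\ell^2)$. It satisfies $1+r_n(t)\sim1$, $\|r(t)\|+\|p(t)\|\lesssim\eps$, and
\begin{equation}\label{qbound}
|q_n(t)-q_0(0)|\lesssim(|n|+|t|)^{\frac12}.
\end{equation}
\end{lem}

\begin{proof}
With $V(a)=(1+a)^{-2}-1+2a\ge0$, equation \eqref{CM} reads
\begin{equation}\label{rp}
\dot r_n=p_{n+1}-p_n,\qquad \dot p_n=\sum_{m\ge1}m^{-3}\big\{V'(S_mr)_n-V'(S_mr)_{n-m}\big\}.
\end{equation}
This is a smooth vector field on the open set $\{\inf_nr_n>-1\}$ of $\ell^2\times\ell^2$. It conserves $\frac12\|p\|^2+\sum_{m,n}m^{-2}V(S_mr)_n$. The terms with $m=1$ keep the gaps in a compact subset of $(0,\infty)$, where $V(a)\sim a^2$. This gives global existence and the first two bounds. The sequence $q(t)-q(0)$ has norm $O(|t|)$ and its difference sequence has norm $O(1)$. Hence it is $O(|t|^{1/2})$ in $\ell^\infty$, and \eqref{qbound} follows.
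\end{proof}

\begin{lem}\label{lem:dA}
For $t\ge1$, we have $\sum_{|n|\le4t}|q_n(t)-d(t,n)|\lesssim\eps t$.
\end{lem}

\begin{proof}
Let $q^{\rm lin}$ solve the linearized equation with the same data, and let $N=\lfloor\pi t\rfloor$. Then
\begin{align*}
q^{\rm lin}(t)-q(0)&=\frac{\cos t\omega(D)-1}{e^{iD}-1}r(0)+\frac{\sin t\omega(D)}{\omega(D)}p(0),\\
d(t)-q(0)&=\frac{\cos ND-1}{e^{iD}-1}r(0)+\frac{i\sin ND}{\pi(e^{iD}-1)}p(0)+O_{\ell^2}(\eps).
\end{align*}
For $|k|\le\pi$, the symbols differ by $O(\min(1+t|k|,|k|^{-1}))$. Thus $\|q^{\rm lin}-d\|\lesssim\eps t^{1/2}$.

By \eqref{avg}, the nonlinear part of \eqref{rp} has the form $\Sigma_n-\Sigma_{n-1}$ with $\|\Sigma\|_{\ell^1}\lesssim\eps^2$. Hence
\[
q-q^{\rm lin}=\int_0^t\frac{\sin\tau\omega(D)}{\omega(D)}(1-e^{-iD})\Sigma(t-\tau)\,d\tau .
\]
Let $\chi\in C_0^\infty(-1,1)$ equal $1$ near $0$. The difference sequence of $q-q^{\rm lin}$ has norm $O(\eps)$, so $\|(1-\chi(t^{1/2}D))(q-q^{\rm lin})\|\lesssim\eps t^{1/2}$. In the integrand we may replace $\omega(k)$ by $\pi k-\frac12k|k|$. After multiplication by $\chi(t^{1/2}k)$, the symbol equals $\sum_\pm e^{\pm i\lfloor\pi\tau\rfloor k}a_\pm(k)$, where $a_\pm$ is supported in $|k|\le t^{-1/2}$, $|a_\pm|\lesssim1$, and $|a'_\pm|\lesssim t^{1/2}$. The Fourier coefficients of $a_\pm$ have $\ell^1$ norm $\lesssim\|a_\pm\|_{L^2}^{1/2}\|a_\pm\|_{H^1}^{1/2}\lesssim1$. Therefore $\|\chi(t^{1/2}D)(q-q^{\rm lin})\|_{\ell^1}\lesssim\eps^2t$. The Cauchy--Schwarz inequality completes the proof.
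\end{proof}

To a state we associate the operators $(Xf)_n=x_nf_n$ and
\[
(Lf)_n=p_nf_n+i\sum_{l\ne n}\frac{f_l}{x_n-x_l},\qquad (Af)_n=\sum_{l\ne n}\frac{f_n-f_l}{(x_n-x_l)^2}.
\]
At equilibrium, $A=\omega(D)$, and $L=L_0$ has the symbol $\pi-k$ on $(0,2\pi)$. Since $\sum_{n\ne l}|q_n-q_l|^2|n-l|^{-4}\lesssim\|r\|^2$, the operator $L-L_0$ is Hilbert--Schmidt. Thus $L$ is bounded and self-adjoint, with essential spectrum $[-\pi,\pi]$. We also set
\[
h_n:=\sum_{l\ne n}\frac1{x_n-x_l},\qquad g:=p+ih .
\]
Pairing the terms $l=n\pm m$, we find
\begin{equation}\label{gu}
g=u+i\Nc(r),\qquad \Nc(r)_n:=\sum_{m\ge1}\frac{F_0(S_mr)_{n-m}-F_0(S_mr)_n}m,
\end{equation}
where $F_0(a)=a^2/(1+a)$. In particular, $g\in\ell^2$ by \eqref{avg}.

From now on, $X$, $L$, and $g$ without a time argument refer to the initial state. Let $U(t)$ be the unitary solution to $\dot U=-iA(t)U$, $U(0)=I$, and let
\[
H_t:=X+tL .
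\]

\begin{prop}\label{prop:lax}
The operators $U(t)^{\pm1}$ are bounded on $D(X)$ and on its dual $D(X)^*=\{f:\lr n^{-1}f\in\ell^2\}$. We have
\begin{equation}\label{lax}
L(t)U(t)=U(t)L,\quad X(t)U(t)=U(t)H_t,\quad U(t)\one=\one,\quad g(t)=U(t)g,
\end{equation}
where the second identity holds as a map from $\ell^2$ to $D(X)^*$.
\end{prop}

\begin{proof}
The commutator $[A,X]$ has the entries $(x_n-x_l)^{-1}$ and is bounded. Hence $A(t)$ is a continuous family of bounded operators on $D(X)$ and, by duality, on $D(X)^*$. The equations $\dot L=-i[A,L]$ and $\dot X=L-i[A,X]$ are verified entry by entry as in the finite case \cite{Mos,OP}; all sums converge absolutely. Together with $A\one=0$, they give the first three identities.

Termwise differentiation gives $\dot h=-Ap$. For finitely many particles, the Lax equation applied to $\one$ gives $(Ah)_n=2\sum_{l\ne n}(x_n-x_l)^{-3}$. We apply this identity to the particles $|l|\le N$. The truncated sums $h_l$ converge as $N\to\infty$, and they are $O(\log(2+|l|))$ uniformly in $N$ because $q_l=O(\lr l^{1/2})$. Dominated convergence yields $\dot p=Ah$. Thus $\dot g=-iAg$.
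\end{proof}

Since $H_tf/t\to Lf$ for $f\in D(X)$, we have
\begin{equation}\label{src}
\chi(H_t/t)\to\chi(L)\quad\text{strongly as }t\to\infty
\end{equation}
for every bounded continuous function $\chi$.

\section{Spectral analysis}\label{S:spec}

For $z\notin\{x_n\}$, set $b_z:=(X-z)^{-1}\one$ and $M(z):=\sum_n(x_n-z)^{-1}$. Partial fractions give
\begin{equation}\label{Lb}
Lb_z=(iM(z)+g-ib_z)\,b_z,
\end{equation}
with pointwise products. Comparing $M(z)$ with $-\pi\cot\pi z$ and using $q_n=O(\lr n^{1/2})$, we obtain, for fixed $y\in\R$,
\begin{equation}\label{Masy}
M(y+is)=i\pi\sgn s+O(|s|^{-\frac12})\qquad(|s|\ge1).
\end{equation}

The operator $L$ does not preserve $D(X)$. We therefore use the space $\Dc:=D(X)+\mathbb Cb_i$. For $f\in\Dc$, there is a unique constant $c_0(f)$ such that
\[
Yf:=Xf-c_0(f)\one\in\ell^2 .
\]
The space $\Dc$ is complete under the norm $\|f\|+\|Yf\|+|c_0(f)|$, and $c_1(f):=\sum_nf_n$ is a bounded functional on it.

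\begin{lem}\label{lem:comm}
For every smooth $\chi$, the operator $\chi(L)$ preserves $\Dc$. For $f\in\Dc$, we have
\begin{gather}
YLf=LYf-if+c_0(f)g,\qquad c_0(Lf)=ic_1(f),\label{comm}\\
c_0\big((L^2-\pi^2)f\big)=i\lr{f,g}.\label{c0}
\end{gather}
Moreover,
\begin{equation}\label{ric}
M'(z)=M(z)^2+\pi^2+2\sum_n\frac{h_n}{x_n-z}.
\end{equation}
\end{lem}

\begin{proof}
Writing $x_n=(x_n-x_l)+x_l$ in the definition of $L$, we get
\[
x_n(Lf)_n=i(c_1(f)-f_n)+(LYf)_n+c_0(f)g_n .
\]
Thus $L$ is bounded on $\Dc$, and \eqref{comm} holds. The functional $c_1(Lf)-\lr{f,g}$ vanishes on finitely supported sequences, hence on $D(X)$. It is therefore a constant multiple of $c_0(f)$. By \eqref{Lb}, its value at $b_z$ is
\[
iM(z)^2-iM'(z)+2i\sum_n\frac{h_n}{x_n-z}.
\]
Letting $z=is$, $s\to\infty$, we see that the constant is $-i\pi^2$. This proves \eqref{c0} and \eqref{ric}.

Let $f_\tau=e^{-i\tau L}f$. By \eqref{c0} and \eqref{comm},
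\begin{equation}\label{flow}
(\partial_\tau^2+\pi^2)c_0(f_\tau)=-i\lr{f_\tau,g},\qquad
\partial_\tau\big\{e^{i\tau L}(Y+\tau)f_\tau\big\}=-ic_0(f_\tau)e^{i\tau L}g .
\end{equation}
Hence $e^{-i\tau L}$ has norm $O(\lr\tau^2)$ on $\Dc$. We may assume that $\chi$ has compact support, and Fourier inversion gives the first assertion.
\end{proof}

Let $\lac$ be the spectral subspace of $L$ for $(-\pi,\pi)$. Let $\lambda_j$ be the eigenvalues outside $[-\pi,\pi]$, and let $g^j$ and $g^{\rm ac}$ be the projections of $g$ onto $\ker(L-\lambda_j)$ and $\lac$. The eigenvalue identity below is the analogue of Wu's identity \cite{Wu} for the Benjamin--Ono equation.

\begin{prop}\label{prop:spec}
The spectrum of $L$ is purely absolutely continuous in $(-\pi,\pi)$, and $g=g^{\rm ac}+\sum_jg^j$. Each $\lambda_j$ is simple, $g^j\in\Dc$, and
\begin{equation}\label{eig}
\|g^j\|^2=\lambda_j^2-\pi^2,\qquad c_0(g^j)=i,\qquad \Im\lr{Yg^j,g^j}=-\lambda_j .
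\end{equation}
\end{prop}

\begin{proof}
The space $\ker(L-\lambda_j)$ has finite dimension and $\Dc$ is dense, so Lemma \ref{lem:comm} shows that every eigenvector $f$ belongs to $\Dc$. Pairing \eqref{comm} with $f$ and using \eqref{c0}, we get $|\lr{f,g}|^2=(\lambda_j^2-\pi^2)\|f\|^2$. This gives simplicity and the first two identities in \eqref{eig}. The third follows from $c_1(g^j)=\lambda_j$ and $\Im\lr{Yf,f}=-\Im\big(c_0(f)\overline{c_1(f)}\big)$.

Now let $f\ne0$ be finitely supported with $\sum_nf_n=0$. Such vectors are dense in $\ell^2$. Set $R_z=(L-z)^{-1}$ and $G(z)=\lr{R_zf,f}$. Since $c_0(f)=c_0(Lf)=0$, \eqref{c0} gives $c_0(R_zf)=i\lr{R_zf,g}/(z^2-\pi^2)$. We use \eqref{comm} for $R_zf$, apply $R_z$, and pair with $f$. The result is
\begin{equation}\label{G}
G'(z)=\frac{\lr{R_zf,g}\lr{R_zg,f}}{z^2-\pi^2}+i\lr{R_zXf,f}-i\lr{R_zf,Xf}.
\end{equation}
Taking $z=\pm\pi+i\eta$, multiplying by $\eta^3$, and letting $\eta\downarrow0$, we find that $g$ is orthogonal to $\ker(L\mp\pi)$. This proves the decomposition of $g$.

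Let $\mu$ be the spectral measure of $f$. Poltoratski's theorem \cite{Plt,JL} states that, for $a\in L^1(\mu)$,
\[
\frac1{G(\lambda+i\eta)}\int\frac{a(\lambda')\,d\mu(\lambda')}{\lambda'-\lambda-i\eta}\to a(\lambda)\qquad(\eta\downarrow0)
\]
for almost every $\lambda$ with respect to the singular part of $\mu$. Also $|G(\lambda+i\eta)|\to\infty$ at almost every such point. If the singular part charged $(-\pi,\pi)$, then \eqref{G} would give a point $\lambda$ there at which
\[
-1/G\to0,\qquad (-1/G)'=G'/G^2\to\frac{|a(\lambda)|^2}{\lambda^2-\pi^2}\le0 .
\]
Here $a\,d\mu$ is the spectral measure of the pair $f,g$. This contradicts the bound $\Im(-1/G(\lambda+i\eta))\ge\eta/\|f\|^2$.
\end{proof}

We next consider two states that \emph{agree on the left}: for some $N$, we have $x_n=x_n'$ and $p_n=p_n'$ for all $n\le N$. Primes mark the objects attached to the second state. Let $\Pi$ be the projection onto the sites $n\le N$. Fix $y\in(x_N,\min(x_{N+1},x'_{N+1}))$, and write
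\[
z=y+is,\qquad \rho_z:=(L+\pi\sgn s)\,b_z .
\]
By \eqref{Lb} and \eqref{Masy},
\begin{equation}\label{rho}
\|\rho_z\|\lesssim\lr s^{-1}.
\end{equation}

\begin{lem}\label{lem:flux}
If two states agree on the left, then
\begin{equation}\label{flux}
i\lr{(L\Pi-\Pi L')f',f}=\frac1{2\pi}\int_\R\lr{f',b'_{\bar z}}\,\overline{\lr{f,b_z}}\,ds\qquad(f,f'\in\ell^2).
\end{equation}
As $\tau\to+\infty$, the operator $e^{i\tau L}e^{-i\tau L'}$ converges strongly on $(\lac)'$ to a unitary map $\mathcal V:(\lac)'\to\lac$.
\end{lem}

\begin{proof}
The $(n,l)$ entry of $L\Pi-\Pi L'$ is $i|x_n-x_l'|^{-1}$ if $y$ lies between $x_n$ and $x'_l$, and is zero otherwise. For nonzero real $a_1,a_2$, we have
\begin{equation}\label{res}
\int_\R\frac{ds}{(a_1-is)(a_2-is)}=
\begin{cases}-2\pi|a_1-a_2|^{-1},&a_1a_2<0,\\0,&a_1a_2>0.\end{cases}
\end{equation}
This proves \eqref{flux} for finitely supported sequences. It extends to $\ell^2$ by Hilbert's inequality, because $|(b_z)_n|\lesssim(1+|n|+|s|)^{-1}$.

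Let $\chi\in C_0^\infty(-\pi,\pi)$, $f\in\chi(L)\Dc$, and $f_\tau=e^{-i\tau L}f$. By \eqref{c0} and absolute continuity,
\[
c_0(f_\tau)=i\lr{(L^2-\pi^2)^{-1}f_\tau,g}\to0 .
\]
Then \eqref{flow} gives $(X+\tau)f_\tau=c_0(f_\tau)\one+o_{\ell^2}(\tau)$. Dividing by $x_n+\tau$ for $n>N$, we obtain
\begin{equation}\label{left}
(1-\Pi)e^{-i\tau L}f\to0\qquad(\tau\to+\infty).
\end{equation}
By density, this holds for all $f\in\lac$.

Pearson's theorem \cite[Theorem XI.7]{RS} states that $e^{i\tau L}Ke^{-i\tau L'}$ converges strongly on the absolutely continuous subspace of $L'$ if $K$ is bounded and $LK-KL'$ is trace class. We take $K=\chi(L)\Pi\chi(L')$. By \eqref{rho}, $\|\chi(L)b_z\|+\|\chi(L')b_z'\|\lesssim\lr s^{-1}$, so \eqref{flux} gives the trace class condition. If $f'=\chi(L')f'$, then $(K-1)e^{-i\tau L'}f'\to0$, by \eqref{left} for $L'$ and the compactness of $\chi(L)-\chi(L')$. Hence $\mathcal V$ exists. Exchanging the two states produces its inverse.
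\end{proof}

\section{Wave packets}\label{S:packet}

Let $\beta=(\beta_t)_{t\ge1}$ be a family of functions on $\R$ with
\begin{equation}\label{beta}
|\beta_t|=1,\qquad\sup_t\|\partial_x\beta_t\|_{L^2}<\infty .
\end{equation}
For $\psi\in C_0^\infty(-\pi,\pi)$, we define the wave packets
\[
\Psi^\pm_t(x):=t^{-\frac12}\psi\Big(\frac xt\Big)\beta_t(x)\,e^{-i(x\mp\pi t)^2/2t}.
\]
We sample them at the particles and pull them back to time $0$:
\[
\Xi_t^\pm:=U(t)^*\big(\Psi^\pm_t(x_n(t))\big)_{n\in\Z}.
\]
Since $\|r(t)\|\lesssim1$, a Riemann sum shows that $\|\Xi^\pm_t\|\to\|\psi\|_{L^2}$.

We call $\beta$ a \emph{left phase} of the state if $\Xi_t^+$ converges in $\ell^2$ for every $\psi$, and the map $\Omega:\psi\mapsto\lim_{t\to\infty}\Xi_t^+$ extends to a unitary operator from $L^2(-\pi,\pi)$ onto $\lac$. A \emph{right phase} is defined in the same way with $\Xi_t^-$. By \eqref{lin}, $\beta=1$ is both a left and a right phase of every equilibrium $x_n=n+c$.

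The points $x_n(t)$ are uniformly separated. Hence the large sieve inequality
\begin{equation}\label{sieve}
\Big\|\sum_na_ne^{-i\kappa x_n(t)}\Big\|_{L^2_\kappa(0,2\pi)}\lesssim\|a\|
\end{equation}
holds. The next lemma replaces such sums by integrals.

\begin{lem}\label{lem:sample}
Let $\delta>0$ and $\psi\in C_0^\infty(-\pi+2\delta,\pi-2\delta)$. Let $F_t=\Psi_t^+$ or $F_t=t^{-1/2}\psi(\cdot/t)$. Then
\[
\Big\|\sum_nF_t(x_n(t))e^{-i\kappa x_n(t)}-\widehat{F_t}(\kappa)\Big\|_{L^2_\kappa(0,2\pi-\delta)}\to0 .
\]
In the first case, $\widehat{F_t}\to0$ in $L^2(\R\setminus(\delta,2\pi-\delta))$.
\end{lem}

\begin{proof}
In the first case, choose $\chi\in C_0^\infty(\delta,2\pi-\delta)$ equal to $1$ on $[2\delta,2\pi-2\delta]$. In the second, choose $\chi\in C_0^\infty(-\frac\delta2,\frac\delta2)$ equal to $1$ near $0$. Then
\begin{equation}\label{band}
\|(1-\chi(D))F_t\|_{H^1}\to0 .
\end{equation}
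This is clear in the second case. In the first case with $\beta=1$, it follows from nonstationary phase, because the local frequency is $\pi-x/t$. For general $\beta$ we add the bound $\|[\chi(D),\beta_t]F\|_{H^1}\lesssim\|\partial_x\beta_t\|_{L^2}\|F\|_{W^{1,\infty}}$. By \eqref{band}, \eqref{sieve}, and $\sum_n|F(x_n(t))|^2\lesssim\|F\|_{H^1}^2$, we may replace $F_t$ by $\chi(D)F_t$.

Let $\widehat\eta\in C_0^\infty(-2\pi,2\pi)$ equal $1$ for $|k|\le2\pi-\frac\delta2$, and set $\varrho(x)=\sum_n\eta(x_n(t)-x)-1$. Poisson summation gives $\sum_n\eta(n+c)=1$ for every $c$. Hence
\[
|\varrho(x)|\lesssim\sum_n\lr{n-m}^{-3}|q_n(t)-q_m(t)|\qquad\text{for }x\in[x_m(t),x_{m+1}(t)],
\]
and so $\|\varrho\|_{L^2}\lesssim1$. For $0\le\kappa\le2\pi-\delta$, convolution with $\eta$ fixes $e^{-i\kappa x}\chi(D)F_t$. The difference between the sum and the integral is therefore the Fourier transform of $\varrho\,\chi(D)F_t$. Its $L^2$ norm is $O(\|F_t\|_{L^\infty})=O(t^{-1/2})$.
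\end{proof}

\begin{prop}\label{prop:transfer}
Two states that agree on the left have the same left phases. Two states that agree for all large $n$ have the same right phases.
\end{prop}

\begin{proof}
The reflection $(x_n,p_n)\mapsto(-x_{-n},-p_{-n})$ exchanges the two assertions, so we prove the first. Let $\beta$ be a left phase of the primed state, with unitary map $\Omega'$. Fix $\psi$ and $\delta$ as in Lemma \ref{lem:sample}, and write $\Psi=\Psi_t^+$. Set
\[
\Xi(\kappa):=e^{-i\kappa H_t}\Xi_t^+=U(t)^*\big(e^{-i\kappa x_n(t)}\Psi(x_n(t))\big)_n\in D(X),
\]
and define $\Xi'(\kappa)$ with the same $\Psi$. Let $\kappa_0=T/t$ and $\kappa_1=2\pi-\delta$. In this proof, $o(1)$ denotes a quantity whose size vanishes under $\lim_{T\to\infty}\limsup_{t\to\infty}$. We claim that
\begin{equation}\label{claim}
\lr{\Pi\Xi'(\kappa_1),\Xi(\kappa_1)}-\lr{\Pi\Xi'(\kappa_0),\Xi(\kappa_0)}=-\|\psi\|_{L^2}^2+o(1).
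\end{equation}

Because $X\Pi=\Pi X'$, \eqref{flux} shows that the left side equals
\begin{equation}\label{double}
\frac t{2\pi}\int_\R\int_{\kappa_0}^{\kappa_1}\lr{\Xi'(\kappa),b'_{\bar z}}\,\overline{\lr{\Xi(\kappa),b_z}}\,d\kappa\,ds .
\end{equation}
By the definition of $\rho_z$, we have $(H_t+\pi t\sgn s-z)b_z=\one+t\rho_z$. Applying $U(t)$ and using \eqref{lax}, we obtain the exact formula
\[
(U(t)b_z)_n=\frac{1+t\,(U(t)\rho_z)_n}{x_n(t)+\pi t\sgn s-z}.
\]
Accordingly, $\lr{\Xi(\kappa),b_z}=I_z(\kappa)+E_z(\kappa)$, where
\[
I_z=\sum_n\frac{e^{-i\kappa x_n(t)}\Psi(x_n(t))}{x_n(t)+\pi t\sgn s-\bar z},\qquad
E_z=t\sum_n\frac{e^{-i\kappa x_n(t)}\Psi(x_n(t))\overline{(U(t)\rho_z)_n}}{x_n(t)+\pi t\sgn s-\bar z}.
\]
On $\supp\Psi$, the denominators have modulus $\gtrsim t+|s|$ for large $t$. By \eqref{sieve} and \eqref{rho},
\[
\|I_z\|_{L^2(0,2\pi)}\lesssim\frac1{t+|s|},\qquad \|E_z\|_{L^2(0,2\pi)}\lesssim\frac{t^{1/2}}{(t+|s|)\lr s}.
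\]
The same bounds hold for the primed state. Thus the two mixed products contribute $O(t^{-1/2}\log t)$ to \eqref{double}.

For the product $E'_{\bar z}\overline{E_z}$, the integrand in $s$ is $O(\lr s^{-2})$. By dominated convergence, its contribution is $o(1)$ if, for each fixed $s\ne0$,
\begin{equation}\label{Esmall}
t^{\frac12}\|E'_{\bar z}\|_{L^2(\kappa_0,\kappa_1)}=o(1).
\end{equation}
We prove this with an arbitrary $f\in\ell^2$ in place of $\rho'_{\bar z}$. The left side is $O(\|f\|)$, so a set of $f$ with dense span suffices. If $f\perp(\lac)'$, then \eqref{src} shows that $U'(t)f\to0$ in $\ell^2$ on the sites with $x_n'(t)\in\supp\Psi$. If $f=\Omega'\psi_1$ with $\psi_1\in C_0^\infty(-\pi,\pi)$, we may replace $U'(t)f$ by its wave packet, and the phases cancel. Lemma \ref{lem:sample} then gives
\[
t^{\frac12}E'_{\bar z}(\kappa)-t^{\frac12}\widehat{\psi_2}(t\kappa)\to0\ \text{ in }L^2(0,\kappa_1),\qquad
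\psi_2(v):=\frac{\psi(v)\overline{\psi_1(v)}}{v-\pi\sgn s}.
\]
Since $\|\widehat{\psi_2}\|_{L^2(T,\infty)}\to0$ as $T\to\infty$, \eqref{Esmall} follows.

For the product $I'_{\bar z}\overline{I_z}$, we use $s/t$ as the variable of integration. The integrand is then $O(\lr{s/t}^{-2})$. For fixed $s/t\neq0$, the sums $tI_z$ and $tI'_{\bar z}$ are, up to $O(1/t)$ in $L^2$, of the first type in Lemma \ref{lem:sample}. By that lemma, Plancherel's theorem, and dominated convergence, the contribution to \eqref{double} is
\[
t\int_\R\int_\R\frac{|\Psi(x)|^2}{(x+\pi t-z)(x-\pi t-z)}\,dx\,ds+o(1).
\]
By \eqref{res}, this equals $-\|\psi\|_{L^2}^2+o(1)$. We have proved \eqref{claim}.

We first apply \eqref{claim} with both states equal to the primed one. Since $\|\Xi'(\kappa)\|\to\|\psi\|_{L^2}$, it forces
\[
\Pi\Xi'(\kappa_1)=o(1),\qquad(1-\Pi)\Xi'(\kappa_0)=o(1).
\]
For the two given states, \eqref{claim} now reads $\lr{\Xi'(\kappa_0),\Xi(\kappa_0)}=\|\psi\|_{L^2}^2+o(1)$. Both norms tend to $\|\psi\|_{L^2}$, so $\Xi(\kappa_0)=\Xi'(\kappa_0)+o(1)$. By \eqref{src},
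\[
\Xi(0)=e^{iTH_t/t}e^{-iTH_t'/t}\,\Xi'(0)+o(1)=e^{iTL}e^{-iTL'}\Omega'\psi+o(1).
\]
Lemma \ref{lem:flux} gives $\Xi_t^+\to\mathcal V\Omega'\psi$, and $\mathcal V\Omega'$ is unitary onto $\lac$.
\end{proof}

The function $\alpha_+$ varies little on the scale $t^{1/2}$. Indeed, for fixed $C,\delta>0$ and large $t$, Young's inequality gives
\begin{equation}\label{slow}
\int_{-\infty}^{-\delta t}\sup_{|\xi|\le Ct^{1/2}}|\alpha_+(x+\xi)-\alpha_+(x)|^2dx\lesssim t\,\|\alpha_+'\|^2_{L^2(-\infty,-\delta t/2)}=o(t).
\end{equation}

\begin{prop}\label{prop:phase}
For every state, $\beta_t(x)=e^{i\alpha_+(x-\pi t)}$ is a left phase.
\end{prop}

\begin{proof}
For $N\ge1$, define a state $(x^N,p^N)$ that equals the given one for $n\le-N$ and satisfies $x^N_n=n+q_{-N}$, $p_n^N=0$ for $n>-N$. Then $\eps_N:=\|r^N\|+\|p^N\|\to0$.

This state agrees with an equilibrium for large $n$, so $1$ is a right phase of it. Let $\tilde q^N_t$ be the piecewise linear function with $\tilde q^N_t(x_n^N(t))=q_n^N(t)$, and set $\beta_t^N=e^{-2\pi i\tilde q_t^N}$. This family satisfies \eqref{beta}, and
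\[
e^{-i(x+\pi t)^2/2t}=e^{-2\pi ix}e^{-i(x-\pi t)^2/2t}=\beta_t^N(x)\,e^{-i(x-\pi t)^2/2t}\quad\text{at }x=x_n^N(t).
\]
Hence $\beta^N$ is a left phase of the auxiliary state. By Proposition \ref{prop:transfer}, it is also a left phase of the given state. Let $\Omega^N$ be the corresponding unitary map onto $\lac$.

For $|n|\le(\pi-\delta)t$ and large $t$, the function $d$ of the auxiliary state satisfies $-2\pi d^N(t,n)=\alpha_+(n-\pi t)+\gamma_N$ with a constant $\gamma_N$. Lemma \ref{lem:dA}, \eqref{qbound}, and \eqref{slow} therefore give
\[
\limsup_{t\to\infty}\frac1t\int_{|x|\le(\pi-2\delta)t}|\beta_t^N-e^{i\gamma_N}\beta_t|^2dx\lesssim\eps_N .
\]
By \eqref{beta}, the same bound holds if the integral is replaced by the sum over the points $x_n(t)$ in this interval. The vectors $\Xi_t^+$ built from $\beta$ thus satisfy
\[
\limsup_{t\to\infty}\|\Xi_t^+-e^{-i\gamma_N}\Omega^N\psi\|\lesssim\eps_N^{\frac12}\|\psi\|_{L^\infty}.
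\]
As $N$ is arbitrary, $\Xi_t^+$ converges, and its limit defines an isometry $\Omega$ into $\lac$.

The vector $H_t\Xi_t^+/t$ is the pulled-back packet of $v\psi(v)$. Passing to the limit gives $L\Omega=\Omega v$, and likewise $L\Omega^N=\Omega^Nv$. The isometry $(\Omega^N)^*\Omega$ commutes with $v$, so it is multiplication by a unimodular function. Hence $\Omega$ is onto.
\end{proof}

\section{Proof of the main theorem}\label{S:proof}

Let $\Omega$ be the map given by Proposition \ref{prop:phase}. Together with \eqref{qbound} and \eqref{src}, that proposition implies by density that
\begin{equation}\label{modulus}
t\,|(U(t)f)_{\lfloor vt\rfloor}|^2\to|\Omega^*f(v)|^2\quad\text{in }L^1_{\mathrm{loc}}(-\pi,\pi)
\end{equation}
for every $f\in\ell^2$. We combine this with first-order perturbation theory, as in the Birman--Solomyak formula for the spectral shift function \cite{BS}.

\begin{prop}\label{prop:disp}
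The limit \eqref{disp} exists.
\end{prop}

\begin{proof}
Fix $N$. For $\theta\in[0,1]$, multiply the initial values $r_n,p_n$ with $|n|\le N$ by $\theta$, keeping $x_{-N}$ fixed. We mark the resulting objects by $\theta$. By \eqref{lax}, $x_n^\theta(t)$ is a simple isolated eigenvalue of $H_t^\theta$, with the unit eigenvector $e_n=U^\theta(t)^*\delta_n$. It is continuous in $\theta$, and hence
\begin{equation}\label{FH}
\partial_\theta x_n^\theta(t)=t\lr{(\partial_\theta L^\theta)e_n,e_n}+\lr{(\partial_\theta X^\theta)e_n,e_n}.
\end{equation}
We show that both terms, evaluated at $n=\lfloor vt\rfloor$, converge in $L^1_{\mathrm{loc}}(-\pi,\pi)$.

Apart from a finite-rank diagonal part, $\partial_\theta L^\theta$ is a finite linear combination of the matrices $1_{n>m\ge l}(x^\theta_n-x^\theta_l)^{-2}$ and their adjoints. The formula $a^{-2}=\int_0^\infty se^{-sa}ds$ writes each of them as an integral of rank-one operators with norms $O(e^{-cs})$. Thus $\partial_\theta L^\theta=\sum_l\mu_l\lr{\cdot,f_l}f_l$, where the $f_l$ are orthonormal and $\sum_l|\mu_l|$ is bounded uniformly in $\theta$. The first term in \eqref{FH} equals $\sum_l\mu_lt|(U^\theta(t)f_l)_n|^2$. It converges by \eqref{modulus}, and its $L^1$ norm is at most $\sum_l|\mu_l|$.

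The operator $\partial_\theta X^\theta$ is a finite linear combination of projections $1_{(a,\infty)}(X^\theta)$. The spectral measure of $X^\theta/t$ for $e_n$ is that of $X^\theta(t)/t-L^\theta(t)$ for $\delta_n$. Since $L^\theta(t)-L_0$ is bounded in Hilbert--Schmidt norm, we have
\[
\max_{|l|\le t^{1/4}}\|(L^\theta(t)-L_0)\delta_{n+l}\|\le t^{-\frac14}
\]
for all but $O(t^{3/4})$ indices $n$. Along any sequence of the remaining indices with $n/t\to v$, the operator $X^\theta(t)/t-L^\theta(t)$, translated by $n$, converges to $v-L_0$ on finitely supported sequences. The spectral measures therefore converge weakly to the uniform distribution on $[v-\pi,v+\pi]$. Hence $\lr{1_{(a,\infty)}(X^\theta)e_n,e_n}\to\frac{v+\pi}{2\pi}$ boundedly in measure.

Integrating \eqref{FH} in $\theta$, we see that $(q-q^{\theta=0})_{\lfloor vt\rfloor}(t)$ converges in $L^1_{\mathrm{loc}}(-\pi,\pi)$. For $|n|\le(\pi-\delta)t$ and large $t$, the difference $d-d^{\theta=0}$ is a constant. By Lemma \ref{lem:dA}, the $L^1(-\pi,\pi)$ norm of $(q^{\theta=0}-d^{\theta=0})_{\lfloor vt\rfloor}$ tends to zero as $N\to\infty$, uniformly in $t\ge1$. The left side of \eqref{disp} is thus a Cauchy family.
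\end{proof}

To recognize the solitary waves, we use the following characterization. The relation in it is the imaginary part of the B\"acklund transformation used in \cite{IP}, in its rational form.

\begin{lem}\label{lem:rigid}
If a state has $h=0$, then $r=0$. If $h_n=x_n/(x_n^2+w^2)$ for all $n$, where $w=\lambda/(\lambda^2-\pi^2)$ and $|\lambda|>\pi$, then $x_n=Z_\lambda(n-\sigma)$ for some $\sigma\in\R$.
\end{lem}

\begin{proof}
On a gap between two particles, write $M=-P'/P$ with $P$ real. If $h=0$, then \eqref{ric} becomes $P''+\pi^2P=0$, so the poles of $M$ are spaced by $1$.

In the second case, with $\zeta=-iw$,
\[
2\sum_n\frac{h_n}{x_n-z}=\frac{M(z)-M(\zeta)}{z-\zeta}+\frac{M(z)-M(\bar\zeta)}{z-\bar\zeta}.
\]
At $z=\zeta$, \eqref{ric} gives $M(\zeta)^2+\pi^2=-\Im M(\zeta)/\Im\zeta<0$. This forces $M(\zeta)=-i\lambda$. Then \eqref{ric} becomes
\[
(z^2+w^2)(P''+\pi^2P)-2zP'+2\lambda wP=0 .
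\]
Its real solutions are $\Im\{Ce^{i\pi z}(z-i\pi w/\lambda)\}$ with $C\in\mathbb C$. By analytic continuation, the $x_n$ are the real zeros of $P$, and these are the points $Z_\lambda(n-\sigma)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm}]
Proposition \ref{prop:disp} gives \eqref{disp}, and \eqref{eig} gives $\sum_j(\lambda_j^2-\pi^2)\le\|g\|^2$. It remains to prove \eqref{main}.

First, we treat the radiation. We have
\[
\phi(t,x_n(t))=\phi(t,n)+\Big(\pi-\frac nt\Big)q_n(t)-\frac{q_n(t)^2}{2t}.
\]
Since $\alpha_\pm(x)=o(|x|^{1/2})$, \eqref{disp} shows that the last term tends to zero in measure for $n=\lfloor vt\rfloor$, $|v|<\pi$. Also $\Phi(t,n)=\alpha_+(n-\pi t)+(\pi-n/t)d(t,n)$. By \eqref{disp}, \eqref{qbound}, and \eqref{slow},
\[
\phi(t,x_n(t))+\alpha_+(x_n(t)-\pi t)-\phi(t,n)-\Phi(t,n)\to(\pi-v)Q(v)
\]
in measure. Proposition \ref{prop:phase} now yields
\[
t^{\frac12}e^{-i\phi(t,n)-i\Phi(t,n)}(U(t)\Omega\psi)_n\Big|_{n=\lfloor vt\rfloor}\to e^{i(\pi-v)Q(v)}\psi(v)\quad\text{in }L^2(\R)
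\]
for $\psi\in C_0^\infty(-\pi,\pi)$, and then for all $\psi\in L^2(-\pi,\pi)$ because the maps involved are isometries. With $W:=e^{i(\pi-v)Q}\Omega^*g^{\rm ac}$, we conclude that
\begin{equation}\label{rad}
(U(t)g^{\rm ac})_n=t^{-\frac12}W_t(n)e^{i\phi(t,n)+i\Phi(t,n)}+o_{\ell^2}(1).
\end{equation}
In particular, $\|U(t)g^{\rm ac}\|_{\ell^\infty}\to0$.

Second, we treat the eigenvectors. By \eqref{eig},
\[
\zeta_j:=\frac{\lr{Yg^j,g^j}}{\|g^j\|^2}=a_j-iw_j,\qquad a_j\in\R,\quad w_j=\frac{\lambda_j}{\lambda_j^2-\pi^2}.
\]
We have $(H_t-\lambda_jt-\zeta_j)g^j=i\one+f^j$, where $f^j:=Yg^j-\zeta_jg^j$ is orthogonal to $g^j$. The resolvents $(H_t-\lambda_jt-\zeta_j)^{-1}$ are uniformly bounded. They send $(L-\lambda_j)f$ to a vector of norm $O(1/t)$ for each $f\in D(X)$, because
\[
t(L-\lambda_j)f=(H_t-\lambda_jt-\zeta_j)f-(X-\zeta_j)f .
\]
Since $\lambda_j$ is simple, they tend to zero strongly on $(g^j)^\perp$. By \eqref{lax} and Proposition \ref{prop:spec},
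\begin{equation}\label{gres}
\lim_{J\to\infty}\limsup_{t\to\infty}\Big\|g(t)-U(t)g^{\rm ac}-\sum_{j\le J}\frac i{x(t)-\lambda_jt-\zeta_j}\Big\|=0 .
\end{equation}

Finally, we pass from $g$ to $u$. Let $n_j(t)$ be the largest $n$ with $x_n(t)\le\lambda_jt+a_j$, and define $\sigma_j(t)$ by
\[
x_{n_j}(t)-\lambda_jt-a_j=Z_{\lambda_j}(n_j-\sigma_j).
\]
Then $\sigma_j-n_j$ is bounded, and $\sigma_j=\lambda_jt+O(t^{1/2})$ by \eqref{qbound}.

Take any sequence of times tending to infinity and any sequence of sites. Along a subsequence, the translates of $r(t)$ by these sites converge weakly. The sequence $h$ passes to the limit, because the $m$th term in \eqref{gu} is $O(m^{-2})$. After a further extraction, either the sites stay at a bounded distance from one $n_j$, or their distance from each $n_j$ tends to infinity. By \eqref{gres} and Lemma \ref{lem:rigid}, the limit of $r$ is zero in the second case. In the first case,
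\begin{equation}\label{loc}
x_n(t)-\lambda_jt-a_j-Z_{\lambda_j}(n-\sigma_j)\to0\quad\text{for bounded }n-n_j .
\end{equation}
Write $r^j=r^{\lambda_j,\sigma_j(t)}$. Since $\|r^j\|_{\ell^\infty}\le1-\pi^2/\lambda_j^2$, it follows that
\begin{equation}\label{rsup}
\lim_{J\to\infty}\limsup_{t\to\infty}\Big\|r(t)-\sum_{j\le J}r^j\Big\|_{\ell^\infty}=0 .
\end{equation}
By \eqref{loc} and Fatou's lemma, $\limsup_{t\to\infty}\|\sum_{j\le J}r^j\|$ is bounded independently of $J$.

We modify $F_0$ outside a compact subinterval of $(-1,\infty)$ containing all values of $r(t)$ and the $r^j$, so that $F_0''$ is bounded on $\R$. By \eqref{avg}, on bounded subsets of $\ell^2$,
\[
\|\Nc(r)-\Nc(\tilde r)\|\lesssim\sum_{m\ge1}m^{-1}\|S_m(r-\tilde r)\|_{\ell^\infty}\lesssim\|r-\tilde r\|_{\ell^\infty}^{\frac12}.
\]
Moreover, $|F_0(a+a')-F_0(a)-F_0(a')|\lesssim|aa'|$, and the centers $\sigma_j$ separate. Dominated convergence in $m$ shows that $\Nc(\sum_{j\le J}r^j)-\sum_{j\le J}\Nc(r^j)\to0$ in $\ell^2$. With \eqref{rsup}, this gives
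\begin{equation}\label{Nres}
\lim_{J\to\infty}\limsup_{t\to\infty}\Big\|\Nc(r(t))-\sum_{j\le J}\Nc(r^j)\Big\|=0 .
\end{equation}
Each limit configuration in \eqref{loc} has $h=\Im\frac i{Z_{\lambda_j}+iw_j}$, and differentiation gives $\lambda_j(1-Z'_{\lambda_j})=\Re\frac i{Z_{\lambda_j}+iw_j}$. Using \eqref{gu} and arguing along subsequences on which $\sigma_j-n_j$ converges, we obtain
\[
\frac i{x(t)-\lambda_jt-\zeta_j}-i\Nc(r^j)-u^{\lambda_j,\sigma_j(t)}\to0\quad\text{in }\ell^2 .
\]
Combining this with \eqref{gu}, \eqref{rad}, \eqref{gres}, and \eqref{Nres} proves \eqref{main}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Under the assumption, $d(t,\lfloor vt\rfloor)$ and $\Phi(t,\lfloor vt\rfloor)$ converge locally uniformly on $(-\pi,\pi)$. The first assertions follow from Theorem \ref{thm} and \eqref{lin}, extended to $\ell^2$ by density.

For the last assertion, take $x_n=n$ for all $n$, $p_n=\eps/n$ for $n\ge1$, and $p_n=0$ otherwise. Then $g=p$, and $L\to L_0$ in norm as $\eps\to0$. Hence $\|W\|_{L^2}=\|g^{\rm ac}\|\ne0$ for small $\eps>0$. The difference $\Phi(t,\lfloor vt\rfloor)-\frac{\pi-v}{2\pi}\eps\log t$ converges for $|v|<\pi$. Thus $We^{i\Phi}$ tends weakly to zero while its norm stays constant. By \eqref{lin}, the radiation is not asymptotic to any linear solution.
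\end{proof}

\end{document}
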